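\documentclass[a4paper,oneside,11pt,reqno]{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\Mcb}{M_{\mathrm{cb}}}
\newcommand{\inp}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[Polynomially bounded operators]{Polynomially bounded operators not quasisimilar to a contraction}
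\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasisimilarity version of Halmos's similarity problem asks whether every polynomially bounded Hilbert space operator is quasisimilar to a contraction. Pisier showed that similarity may fail, and M\"uller and Tomilov showed that quasisimilarity may fail for power bounded operators. We answer the question in the negative by means of a weighted shift on a one-circuit directed graph, in which the weight of the circuit is an operator. Our example is analytic, and its polynomial bound is as close to $1$ as desired. It has the form $S+K$, where $S$ is the unilateral shift and the singular values of $K$ lie below any prescribed non-increasing sequence that is not summable. This is optimal: we prove that every polynomially bounded trace class perturbation of a contraction is quasisimilar to a contraction.
\end{abstract}

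\maketitle

\section{Introduction}

Contractions on a Hilbert space have a rich structure theory \cite{SF}, and much effort has gone into deciding which operators can be reduced to them. Foguel \cite{F} found a power bounded operator that is not similar to a contraction, and Lebow \cite{L} observed that it is not even polynomially bounded. Halmos \cite{H} then asked, as the sixth of his ten problems, whether polynomial boundedness suffices. Paulsen \cite{Pa} proved that complete polynomial boundedness does, and Pisier \cite{Pi} answered Halmos's question in the negative. For several purposes, such as the existence of hyperinvariant subspaces, the weaker relation of quasisimilarity serves as well as similarity, so both problems were raised again for this relation. M\"uller and Tomilov \cite{MT} settled the first one by constructing a power bounded operator that is not quasisimilar to a contraction. The second one is the subject of this paper.

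Hilbert spaces are complex and separable, and $\cB(\cH)$ is the algebra of bounded operators on $\cH$. We write $\D$ for the open unit disc, $\T$ for its boundary, $m$ for normalized arc length on $\T$, and $\|\cdot\|_\infty$ for the supremum norm over $\D$. The unilateral shift $S$ is multiplication by $z$ on the Hardy space $H^2$. For $T\in\cB(\cH)$, put
\[
M(T):=\sup_{\|p\|_\infty\leqslant 1}\|p(T)\|,\qquad
\Mcb(T):=\sup_{\|P\|_\infty\leqslant 1}\|P(T)\|,
\]
where $p$ runs over polynomials, $P=[p_{ij}]$ runs over square matrices of polynomials of all sizes, and $P(T):=[p_{ij}(T)]$. The operator $T$ is {\it polynomially bounded} if $M(T)<\infty$. It is {\it analytic} if its {\it hyper-range} $\bigcap_{k\geqslant 0}T^k\cH$ is $\{0\}$. The singular values of an operator $K$ are
\[
s_i(K):=\inf\{\|K-F\|:\operatorname{rank}F<i\},\quad i\geqslant 1.
\]

A {\it quasiaffinity} is an injective bounded operator with dense range. We write $T_1\prec T_2$ if $XT_1=T_2X$ for some quasiaffinity $X$, and call $T_1,T_2$ {\it quasisimilar} if $T_1\prec T_2\prec T_1$. A power bounded operator $T$ is of class $C_{0\cdot}$ if $T^kh\to0$ for every $h$, and of class $C_{1\cdot}$ if $T^kh\to0$ only for $h=0$. It is of class $C_{\alpha\beta}$ if $T\in C_{\alpha\cdot}$ and $T^*\in C_{\beta\cdot}$.

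\begin{remark}\label{facts}
The following facts will be used.
\begin{enumerate}
\item[(i)] By the Sz.-Nagy dilation theorem, $\Mcb(C)=1$ for every contraction $C$. An operator $T$ is similar to a contraction if and only if $\Mcb(T)<\infty$ \cite{Pa}.
\item[(ii)] For every $\epsilon>0$, there is an operator $T$ with $M(T)\leqslant 1+\epsilon$ that is not similar to a contraction \cite{Pi}.
\item[(iii)] For $a\in\D$, let $b_a(z):=(z+a)/(1+\overline az)$. If $\sigma(A)\subseteq\D$, then $M(b_a(A))=M(A)$ and $\Mcb(b_a(A))=\Mcb(A)$. Indeed, $b_a$ is an automorphism of $\D$ with inverse $b_{-a}$, and the Taylor series of $P\circ b_{\pm a}$ converges uniformly on a neighbourhood of $\overline\D$.
\end{enumerate}
\end{remark}

We are concerned with the following problem (see \cite{BP}, \cite{MT} and \cite{G} for its background).

\begin{question}\label{Q}
Is every polynomially bounded operator on a Hilbert space quasisimilar to a contraction?
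\end{question}

The answer is affirmative in the class $C_{11}$, whose members are quasisimilar to unitary operators \cite[Chapter II]{SF}. It is also affirmative in the class $C_0$, which consists of the absolutely continuous polynomially bounded operators annihilated by a non-zero function in $H^\infty$ \cite{BP}. The strongest general result we know of is due to Bercovici and Prunaru.

\begin{theorem}[\cite{BP}]
For every polynomially bounded operator $T$, there are contractions $C_1$ and $C_2$ such that $C_1\prec T\prec C_2$.
\end{theorem}

Thus the issue is whether one contraction can serve on both sides. An obstruction to similarity is easily lost under quasisimilarity. For instance, an orthogonal sum of operators, each similar to a contraction, is quasisimilar to a contraction however large the similarity constants are, because each intertwining operator can be multiplied by a small scalar of its own. A counterexample has to rule out such independent rescaling.

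We answer Question \ref{Q} in the negative, and we determine how close to a contraction a counterexample can be. Let $t_1\geqslant t_2\geqslant\cdots>0$.
\begin{itemize}
\item If $\sum_i t_i=\infty$, then for every $\epsilon>0$ there is an operator $K$ with $s_i(K)\leqslant t_i$ for all $i$, such that $M(S+K)\leqslant1+\epsilon$ and $S+K$ is not quasisimilar to a contraction.
\item If $\sum_i t_i<\infty$, then every polynomially bounded operator $C+K$, with $C$ a contraction and $s_i(K)\leqslant t_i$ for all $i$, is quasisimilar to a contraction.
\end{itemize}
We also obtain counterexamples in each of the classes $C_{00}$, $C_{10}$ and $C_{01}$. To our knowledge, these results are new.

The construction rests on an idea of Anand, Chavan and Trivedi \cite{ACT}, who used weighted shifts on a one-circuit directed graph to produce analytic $3$-isometries without the wandering subspace property. In their example a ray is attached to a loop. The weight of the loop survives in a quotient of the shift, yet the shift is analytic, so the loop cannot be split off. We put an infinite orthogonal sum of matrices on the loop. Analyticity then forces each operator in the commutant to act on all the summands through a single function in $H^\infty$, and Fatou's theorem prevents this function from being small on all the bad summands.

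The closest earlier construction is that of Gamal' \cite{G}. She perturbed Pisier's matrices and assembled them into cyclic polynomially bounded operators that are not similar to contractions, and we borrow this way of preparing the summands. Her operators, however, are quasisimilar to $C_0$-contractions or to isometries. The eigenvalues of our summands form a dominating sequence in the sense of Brown, Shields and Zeller \cite{BSZ}, and in particular they violate the Blaschke condition.

The paper is arranged as follows. Section 2 decides when the shifts under consideration are analytic and describes how their commutant acts on the loop (Theorem \ref{commutant}). Section 3 contains the counterexample (Example \ref{construction}). Section 4 proves the positive result for trace class perturbations (Theorem \ref{trace}) and the resulting dichotomy (Corollary \ref{dichotomy}). We end this section by introducing the shifts.

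\subsection{Shifts on a one-circuit graph with an operator weight}

Let $\mathscr G$ be the directed graph with vertices $0,1,2,\ldots$, a loop $(0,0)$, and edges $(n,n+1)$ for $n\geqslant0$. This is the graph of \cite[Example 3.1]{ACT}. We place a Hilbert space $\cX$ at the vertex $0$ and a copy of $\mathbb C$ at every other vertex. The loop carries an operator $R$, and the edge $(0,1)$ carries a functional $\inp{\cdot}{v}$. The edges $(n-1,n)$, $n\geqslant 2$, carry either the weights $1$ or the weights $\sqrt{(n-1)/n}$. Accordingly, we identify the $\ell^2$-space of the ray with a space $\cF$, which is either $H^2$ or the Bergman space $L^2_a$ of normalized area measure on $\D$. Only $\cF=H^2$ is needed to answer Question \ref{Q}.

\begin{definition}
Let $R\in\cB(\cX)$ and $v\in\cX$. The {\it weighted shift $S_{R,v}$ on $\mathscr G$} is the operator on $\cX\oplus\cF$ defined by
\[
S_{R,v}(x\oplus f):=Rx\oplus\big(\inp{x}{v}+zf\big),\quad x\in\cX,\ f\in\cF.
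\]
\end{definition}

By induction on $k\geqslant 1$,
\begin{equation}\label{powers}
S_{R,v}^k(x\oplus f)=R^kx\oplus\Big(z^kf+\sum_{j=0}^{k-1}\inp{R^jx}{v}z^{k-1-j}\Big).
\end{equation}

\begin{assumption}
{\it Throughout, $\cX=\bigoplus_{n\geqslant1}\cX_n$ and $R=\bigoplus_{n\geqslant1}R_n$, where each $\cX_n$ is non-zero and finite-dimensional and $\sigma(R_n)=\{a_n\}$. The points $a_n$ are distinct, lie in $\D\setminus\{0\}$, and satisfy
\[
|a_n|\to1,\qquad \|R_n-a_nI\|\to0.
\]}
\end{assumption}

We write $x_n$ for the component of $x\in\cX$ in $\cX_n$, and $\Pi_n$ for the orthogonal projection of $\cX\oplus\cF$ onto $\cX_n$. Note that $\Pi_nS_{R,v}=R_n\Pi_n$. We also put
\begin{equation}\label{gamma}
\gamma_n:=\max_{z\in\T}\|(z-R_n)^{-1}\|.
\end{equation}
If the components of $v$ are small, then attaching the ray has little effect on the polynomial bound.

\begin{lemma}\label{pb}
If $M(R_n)\leqslant M$ for every $n$, then
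\[
M(S_{R,v})\leqslant M+(1+M)\sum_{n\geqslant1}\gamma_n\|v_n\|.
\]
\end{lemma}

\begin{proof}
Let $p$ be a polynomial with $\|p\|_\infty\leqslant1$. By \eqref{powers}, we have $p(S_{R,v})(x\oplus f)=p(R)x\oplus(pf+q)$, where $q$ is a polynomial satisfying
\[
q(z)=\sum_{n\geqslant1}\inp{(p(z)-p(R_n))(z-R_n)^{-1}x_n}{v_n},\quad z\in\T.
\]
Hence $\|q\|_\cF\leqslant\|q\|_\infty\leqslant(1+M)\|x\|\sum_n\gamma_n\|v_n\|$. Since $M\geqslant1$, we also have $\|p(R)x\oplus pf\|\leqslant M\|x\oplus f\|$.
\end{proof}

\section{Analyticity and the commutant of one-circuit shifts}

The theorem of this section is qualitative. Its conclusion is unaffected when the vectors $v_n$ are multiplied by arbitrarily small non-zero scalars, and this is why it can be combined with Lemma \ref{pb}.

\begin{theorem}\label{commutant}
The shift $S_{R,v}$ is analytic if and only if $v_n$ is a cyclic vector for $R_n^*$ for every $n\geqslant1$. In this case, for every non-zero bounded operator $Z$ commuting with $S_{R,v}$, there is a non-zero $\varphi\in H^\infty$ such that
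\begin{equation}\label{symbol}
\Pi_nZ=\varphi(R_n)\Pi_n,\quad n\geqslant1.
\end{equation}
\end{theorem}

\begin{remark}
The first assertion plays the role of the analyticity criterion \cite[Theorem 2.1]{ACT}. The second one fails badly for $v=0$, since the commutant then contains $\sum_nc_n\Pi_n$ for every bounded scalar sequence $(c_n)$.
\end{remark}

The proof is based on two lemmas. Write $T:=S_{R,v}$ and $\cH:=\cX\oplus\cF$. The set $\Omega:=\D\setminus\{a_n:n\geqslant1\}$ is open, connected and contains $0$. We first associate a meromorphic function with each vector of $\cH$.

\begin{lemma}\label{model}
The set $\Omega$ is disjoint from $\sigma(R)$. For $h=x\oplus f\in\cH$, let
\[
F_h(z):=f(z)+\inp{(z-R)^{-1}x}{v},\quad z\in\Omega.
\]
Then the following hold:
\begin{enumerate}
\item[(i)] $F_{Th}(z)=zF_h(z)$ for $z\in\Omega$.
\item[(ii)] $F_h$ is meromorphic on $\D$, and its principal part at $a_n$ is $\inp{(z-R_n)^{-1}x_n}{v_n}$. This principal part is zero if and only if $x_n\perp R_n^{*j}v_n$ for all $j\geqslant0$.
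\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z\in\D$. For all large $n$, we have $|z-a_n|-\|R_n-a_nI\|\geqslant(1-|z|)/2$, and so $\|(z-R_n)^{-1}\|\leqslant2/(1-|z|)$. Therefore $z-R$ is invertible if $z\in\Omega$. For the same reason, $a_n$ is not in the spectrum of $\bigoplus_{k\neq n}R_k$.

Part (i) follows from the identity $I+(z-R)^{-1}R=z(z-R)^{-1}$. By the previous paragraph, $F_h(z)-\inp{(z-R_n)^{-1}x_n}{v_n}$ is holomorphic near $a_n$. As $R_n-a_nI$ is nilpotent,
\[
\inp{(z-R_n)^{-1}x_n}{v_n}=\sum_{j=0}^{\dim\cX_n-1}\frac{\inp{(R_n-a_nI)^jx_n}{v_n}}{(z-a_n)^{j+1}},
\]
which gives (ii).
\end{proof}

The zeros of these functions describe the ranges of the operators $T-w$.

\begin{lemma}\label{range}
For every $w\in\Omega$,
\begin{equation}\label{ran}
\ran(T-w)=\{h\in\cH:F_h(w)=0\}.
\end{equation}
Moreover, the hyper-range of $T$ is equal to
\[
\{h\in\cH:F_h\equiv0\}=\{x\oplus0:x_n\perp R_n^{*j}v_n\text{ for all }n\geqslant1,\ j\geqslant0\}.
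\]
\end{lemma}

\begin{proof}
The equation $(T-w)(y\oplus g)=x\oplus f$ means that
\[
y=-(w-R)^{-1}x,\qquad (z-w)g=f+\inp{(w-R)^{-1}x}{v}.
\]
Since $(z-w)\cF$ consists of the functions in $\cF$ that vanish at $w$, this proves \eqref{ran}. By Lemma \ref{model}(i) and induction, $h\in T^k\cH$ if and only if $F_h$ vanishes at $0$ to order at least $k$. As $\Omega$ is connected, the hyper-range is $\{h:F_h\equiv0\}$. Finally, $F_{x\oplus f}$ is the sum of $f$ and of all its principal parts. It vanishes identically if and only if all the principal parts vanish and $f=0$. Now apply Lemma \ref{model}(ii).
\end{proof}

For $w\in\Omega$, let $\kappa_w\in\cH$ represent the bounded functional $h\mapsto F_h(w)$. The vector $e:=0\oplus1$ satisfies $F_e\equiv1$, so $\kappa_w\neq0$. By Lemma \ref{model}(i), $T^*\kappa_w=\overline w\kappa_w$. The function $\varphi$ is obtained from these eigenvectors in the manner familiar from Cowen--Douglas theory \cite{CD}.

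\begin{proof}[Proof of Theorem \ref{commutant}]
The first assertion follows from Lemma \ref{range}. Suppose that $T$ is analytic, so that $h\mapsto F_h$ is injective. Let $Z\neq0$ commute with $T$, and put $\varphi:=F_{Ze}$.

Let $h\in\cH$ and $w\in\Omega$. By \eqref{ran}, the vector $h-F_h(w)e$ lies in $\ran(T-w)$, which is invariant under $Z$. Using \eqref{ran} again, we get
\begin{equation}\label{mult}
F_{Zh}(w)=\varphi(w)F_h(w).
\end{equation}
In other words, $Z^*\kappa_w=\overline{\varphi(w)}\kappa_w$, and hence $|\varphi|\leqslant\|Z\|$ on $\Omega$. The singularities of $\varphi$ are therefore removable, and $\varphi\in H^\infty$. Since $Z\neq0$ and $h\mapsto F_h$ is injective, \eqref{mult} shows that $\varphi\neq0$.

The matrix function $(\varphi(z)-\varphi(R_n))(z-R_n)^{-1}$ is holomorphic near $a_n$. Hence the principal part of $\varphi F_h$ at $a_n$ is $\inp{(z-R_n)^{-1}\varphi(R_n)\Pi_nh}{v_n}$. Comparing principal parts in \eqref{mult} gives
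\[
\big\langle(z-R_n)^{-1}\big(\Pi_nZh-\varphi(R_n)\Pi_nh\big),\,v_n\big\rangle\equiv0.
\]
As $v_n$ is cyclic for $R_n^*$, Lemma \ref{model}(ii) yields \eqref{symbol}.
\end{proof}

We record the consequence for operators that factor through a contraction.

\begin{corollary}\label{obstruction}
Suppose that $T=S_{R,v}$ is analytic. Let $C\in\cB(\cK)$ be a contraction, and let $X:\cK\to\cH$ and $Y:\cH\to\cK$ be bounded operators with $TX=XC$, $YT=CY$ and $XY\neq0$. Then there is a non-zero $\varphi\in H^\infty$ such that
\[
\Mcb(R_n)\leqslant\|X\|\,\|Y\|\,\|\varphi(R_n)^{-1}\|
\]
whenever $\varphi(R_n)$ is invertible.
\end{corollary}

\begin{proof}
Apply Theorem \ref{commutant} to $Z=XY$. For every polynomial $p$,
\[
\varphi(R_n)p(R_n)=\Pi_nZp(T)|_{\cX_n}=\Pi_nXp(C)Y|_{\cX_n}.
\]
Multiply on the left by $\varphi(R_n)^{-1}$, apply the resulting identity to each entry of a matrix polynomial, and use $\Mcb(C)=1$.
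\end{proof}

\section{Polynomially bounded shifts not quasisimilar to a contraction}

The summands on the loop will be M\"obius transforms of the matrices in the next lemma. Finite-dimensional forms of Pisier's theorem appear in \cite{Pi} and \cite{G}. We derive the form needed here from Remark \ref{facts}.

\begin{lemma}\label{matrices}
Let $\epsilon>0$. For every $k\geqslant1$, there is a nilpotent matrix $A_k$ such that $M(A_k)\leqslant1+\epsilon/2$, $\Mcb(A_k)>k$, and $A_k^*$ has a cyclic vector.
\end{lemma}

\begin{proof}
By Remark \ref{facts}, there is an operator $B$ with $M(B)\leqslant1+\epsilon/4$ and $\Mcb(B)=\infty$. Choose an $r\times r$ matrix polynomial $P$ with $\|P\|_\infty\leqslant1$ and unit vectors $x,y$ such that $|\inp{P(B)x}{y}|>k$.

Let $J_N$ be the compression of the operator $M_z$ on $L^2(\T)$ to the span of $1,z,\ldots,z^{N-1}$, and put $B_N:=B\otimes J_N$. Then $B_N^N=0$. For a polynomial $p$, the operator $p(B_N)$ is a compression of $p(B\otimes M_z)$, which is multiplication by the operator function $p(zB)$. Hence $M(B_N)\leqslant M(B)$. The unit vector $\xi_N:=N^{-1/2}\sum_{j=0}^{N-1}z^j$ satisfies $\inp{J_N^j\xi_N}{\xi_N}=1-j/N$ for $0\leqslant j\leqslant N$. Thus
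\[
\inp{P(B_N)(x\otimes\xi_N)}{y\otimes\xi_N}\to\inp{P(B)x}{y}\quad\text{as }N\to\infty.
\]
Fix $N$ with $\|P(B_N)(x\otimes\xi_N)\|>k$. The $r$ components of $x\otimes\xi_N$ generate a $B_N$-invariant subspace of finite dimension $d$. The restriction $A$ of $B_N$ to this subspace is nilpotent, with $M(A)\leqslant1+\epsilon/4$ and $\|P(A)\|>k$.

In a suitable orthonormal basis, $A$ is strictly upper triangular. Obtain $A_k$ by perturbing the superdiagonal entries of $A$ so that none of them is zero. Then $A_k$ is nilpotent, and the first basis vector is cyclic for $A_k^*$. The coefficients of a polynomial $p$ are bounded by $\|p\|_\infty$, so
\[
M(A_k)\leqslant M(A)+\sum_{j=1}^{d-1}\|A_k^j-A^j\|.
\]
For a small enough perturbation, $M(A_k)\leqslant1+\epsilon/2$ and $\|P(A_k)\|>k$.
\end{proof}

\begin{example}\label{construction}
Let $0<\epsilon\leqslant1$, and let $t_1\geqslant t_2\geqslant\cdots>0$ satisfy $\sum_it_i=\infty$. By Cauchy's condensation test, $\sum_i\min\{t_i,1/i\}=\infty$, so we may assume that $t_i\leqslant1/i$. Let $A_k$ be as in Lemma \ref{matrices}, let $d_k$ be its size, and let $u_k$ be a unit cyclic vector for $A_k^*$.

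\smallskip
{\it The eigenvalues.} Fix a sequence $l_1,l_2,\ldots$ of positive integers in which every positive integer occurs infinitely often. We define positive integers $k_n$ and positive rational numbers $\delta_n$ in stages, and write
\[
D_n:=d_{k_1}+\cdots+d_{k_n},\qquad\theta_n:=\delta_1+\cdots+\delta_n,\qquad D_0=\theta_0=0.
\]
Put $N_0:=0$. At stage $j\geqslant1$, for $n=N_{j-1}+1,N_{j-1}+2,\ldots$, set $k_n:=l_j$ and choose a rational number $\delta_n$ with
\begin{equation}\label{delta}
\frac{t_{D_n}}{16d_{k_n}}\leqslant\delta_n\leqslant\frac{t_{D_n}}{8d_{k_n}}.
\end{equation}
The stage ends at the first index $n=N_j$ for which $\theta_n-\theta_{N_{j-1}}\geqslant2\pi$. Such an index exists, because within a stage the $D_n$ run through an arithmetic progression, and a non-increasing non-summable sequence is non-summable along every arithmetic progression. Define
\[
a_n:=(1-\delta_n)e^{i\theta_n},\quad n\geqslant1.
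\]
Since $0<\delta_n\leqslant1/(8n)$, the $a_n$ are non-zero and $|a_n|\to1$. They are distinct, because the $\theta_n$ are distinct rational numbers and $\pi$ is irrational. The intervals $[\theta_{n-1},\theta_n]$ of any one stage cover an interval of length $2\pi$. Consequently, for every $\zeta\in\T$ and every $k\geqslant1$, the set
\begin{equation}\label{dominating}
\mathscr N(\zeta,k):=\{n\geqslant1:k_n=k,\ |\zeta-a_n|\leqslant2\delta_n\}
\end{equation}
is infinite.

\smallskip
{\it The weight of the loop.} Let $\cX_n:=\mathbb C^{d_{k_n}}$ and $R_n:=b_{a_n}(A_{k_n})$. Then $\sigma(R_n)=\{a_n\}$, and Remark \ref{facts}(iii) gives
\begin{equation}\label{bounds}
M(R_n)\leqslant1+\epsilon/2\leqslant2,\qquad\Mcb(R_n)>k_n.
\end{equation}
We have
\begin{equation}\label{mobius}
b_a(z)-a=\frac{(1-|a|^2)z}{1+\overline az}=(1-|a|^2)\sum_{j\geqslant1}(-\overline a)^{j-1}z^j.
\end{equation}
Since $\|A_k^j\|\leqslant2$ and $A_k^{d_k}=0$, it follows that $\|R_n-a_nI\|\leqslant4(d_{k_n}-1)\delta_n$, which tends to $0$ by \eqref{delta}. Thus $R:=\bigoplus_nR_n$ satisfies the standing assumption. Moreover,
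\begin{equation}\label{near}
\|R_n-e^{i\theta_n}I\|\leqslant4d_{k_n}\delta_n\leqslant t_{D_n}/2.
\end{equation}

\smallskip
{\it The weight of the edge $(0,1)$.} The spectra of the $R_n^*$ are disjoint. By Hermite interpolation, for $1\leqslant r\leqslant N$ there is a polynomial $q_{N,r}$ such that $q_{N,r}(R_r^*)=I$ and $q_{N,r}(R_n^*)=0$ for all $n\leqslant N$ with $n\neq r$. Put $L_n:=\max\{\|q_{N,r}\|_\infty:r\leqslant N\leqslant n\}$. With $\gamma_n$ as in \eqref{gamma}, define $v\in\cX$ by
\begin{equation}\label{v}
v_n:=2^{-n}\min\Big\{\frac{\epsilon}{6\gamma_n},\,\frac{t_{D_n}}4,\,\frac1{L_n}\Big\}\,u_{k_n},\quad n\geqslant1.
\end{equation}

\smallskip
{\it The shift $T:=S_{R,v}$ on $\cH=\cX\oplus\cF$ has the following properties:
\begin{enumerate}
\item[(i)] $T$ is analytic and $M(T)\leqslant1+\epsilon$.
\item[(ii)] If $C$ is a contraction and $X,Y$ are bounded operators with $TX=XC$ and $YT=CY$, then $XY=0$. In particular, $T$ is not quasisimilar to a contraction.
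\item[(iii)] If $\cF=H^2$, then $T$ is unitarily equivalent to $S+K$, where $s_i(K)\leqslant t_i$ for all $i\geqslant1$.
\item[(iv)] $T$ is of class $C_{10}$ if $\cF=H^2$, and of class $C_{00}$ if $\cF=L^2_a$.
\end{enumerate}}

\smallskip
{\it Verification of} (i). The matrix $A_{k_n}=b_{-a_n}(R_n)$ is a polynomial in $R_n$, so $v_n$ is cyclic for $R_n^*$. By Theorem \ref{commutant}, $T$ is analytic. By Lemma \ref{pb}, \eqref{bounds} and \eqref{v},
\[
M(T)\leqslant1+\frac\epsilon2+3\cdot\frac\epsilon6=1+\epsilon.
\]

\smallskip
{\it Verification of} (ii). Suppose that $XY\neq0$, and let $\varphi$ be given by Corollary \ref{obstruction}. As $\varphi$ is a non-zero function in $H^\infty$, it has a non-zero non-tangential limit $c$ at some point $\zeta\in\T$. Fix $k\geqslant1$, and let $n$ belong to the infinite set $\mathscr N(\zeta,k)$ of \eqref{dominating}. For $|z|\leqslant1/5$, formula \eqref{mobius} gives $|b_{a_n}(z)-a_n|\leqslant\delta_n/2$, and hence
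\[
|\zeta-b_{a_n}(z)|\leqslant\tfrac52\delta_n\leqslant5\big(1-|b_{a_n}(z)|\big).
\]
It follows that $\varphi\circ b_{a_n}\to c$ uniformly on $\{|z|\leqslant1/5\}$ as $n\to\infty$ in $\mathscr N(\zeta,k)$. Since $\sigma(A_k)=\{0\}$, along this set we have
\[
\varphi(R_n)=(\varphi\circ b_{a_n})(A_k)\to cI.
\]
Corollary \ref{obstruction} and \eqref{bounds} now give $k\leqslant\|X\|\,\|Y\|/|c|$. This is impossible, because $k$ is arbitrary and $c$ does not depend on $k$. Thus $XY=0$, and so $X$ and $Y$ cannot both be quasiaffinities.

\smallskip
{\it Verification of} (iii). Let $(e_j)_{j\geqslant1}$ be an orthonormal basis of $\cX$ such that the vectors $e_j$, $D_{n-1}<j\leqslant D_n$, span $\cX_n$. For $j$ in this range, put
\[
\zeta_j:=e^{i\theta_n},\qquad\rho_j:=2^{-j-3}t_{D_n},\qquad\alpha_j:=(1-\rho_j^2)^{1/2}\zeta_j,
\]
and define a unitary operator $U$ on $\cX$ by $Ue_j=\zeta_je_j$. Since $1-|\alpha_j|\leqslant\rho_j$, the $\alpha_j$ are the zeros of a Blaschke product $\Theta$. The Malmquist--Takenaka functions
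\[
g_j(z):=\frac{\rho_j}{1-\overline{\alpha_j}z}\prod_{r<j}b_{-\alpha_r}(z),\quad j\geqslant1,
\]
form an orthonormal basis of $H^2\ominus\Theta H^2$ (see \cite{N}). Hence the formulas $W(e_j\oplus0):=g_j$ and $W(0\oplus f):=\Theta f$ define a unitary operator $W:\cH\to H^2$. The function $(z-\alpha_j)g_j$ is $\rho_j$ times an inner function, so $\|(S-\zeta_j)g_j\|\leqslant2\rho_j$.

Write $K_0:=T-W^*SW=K_1+K_2+K_3$, where
\[
K_1:=(R-U)\oplus0,\quad K_2(x\oplus f):=0\oplus\inp xv,\quad K_3:=(U\oplus S)-W^*SW.
\]
All three operators vanish on $0\oplus H^2$. On the subspace $\big(\bigoplus_{r\geqslant n}\cX_r\big)\oplus H^2$, by \eqref{near}, \eqref{v} and the preceding paragraph, their norms are at most
\[
\frac{t_{D_n}}2,\qquad\sum_{r\geqslant n}\|v_r\|\leqslant\frac{t_{D_n}}4,\qquad\sum_{j>D_{n-1}}2\rho_j\leqslant\frac{t_{D_n}}4,
\]
respectively. This subspace has codimension $D_{n-1}$. Therefore $s_i(K_0)\leqslant t_{D_n}\leqslant t_i$ whenever $D_{n-1}<i\leqslant D_n$, and we may take $K:=WK_0W^*$.

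\smallskip
{\it Verification of} (iv). By (i) and Lemma \ref{range}, the eigenvectors $\kappa_w$, $w\in\Omega$, of $T^*$ span a dense subspace of $\cH$. Since $T$ is power bounded, $T^{*k}\to0$ strongly for both choices of $\cF$.

Let $\cF=H^2$. As $M(R_n^*)=M(R_n)\leqslant2$, it follows from \eqref{v} that
\[
\|q_{N,r}(R^*)v-v_r\|\leqslant\sum_{n>N}2L_N\|v_n\|\leqslant2^{1-N},\quad N\geqslant r.
\]
Hence the closed $R^*$-invariant subspace generated by $v$ contains every $v_r$, and so every $\cX_r$. Thus $v$ is cyclic for $R^*$. By \eqref{powers},
\[
\|T^k(x\oplus f)\|^2\geqslant\|f\|^2+\sum_{j=0}^{k-1}|\inp{x}{R^{*j}v}|^2,
\]
so $T^k(x\oplus f)\to0$ only if $x\oplus f=0$.

Let $\cF=L^2_a$. If $x$ has finitely many non-zero components, then $\|R^jx\|$ decays geometrically. By \eqref{powers} and dominated convergence,
\[
\|T^k(x\oplus f)\|\leqslant\|R^kx\|+\|z^kf\|+\sum_{j=0}^{k-1}\frac{|\inp{R^jx}{v}|}{\sqrt{k-j}}\to0.
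\]
Such vectors are dense and $T$ is power bounded, so $T^k\to0$ strongly.\qed
\end{example}

\begin{remark}
Quasisimilarity to a contraction passes to adjoints. Thus, for $\cF=H^2$, the operator $T^*$ is a counterexample of class $C_{01}$, and $C_{11}$ is the only one of the four classes $C_{\alpha\beta}$ in which Question \ref{Q} has an affirmative answer. Furthermore, $T^*$ belongs to the Cowen--Douglas class $B_1(\D)$ of \cite{CD}. Indeed, for every $w\in\D$, the operator $T-w$ is Fredholm of index $-1$ by (iii), and it is injective because $F_{(T-w)h}=(z-w)F_h$. We have already seen that the vectors $\kappa_w$ span a dense subspace.
\end{remark}

\section{A trace class dichotomy}

In Example \ref{construction}, the divergence of $\sum_it_i$ allows the eigenvalues to wind around the circle infinitely often. We now show that no construction can dispense with this condition. The plan is to damp the defect of the operator by an outer function until it becomes square summable along orbits, in the spirit of Kato's smooth perturbations \cite{Ka}.

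A polynomially bounded operator $T$ is {\it absolutely continuous} if $p\mapsto p(T)$ extends to a weak$^*$ continuous homomorphism from $H^\infty$ into $\cB(\cH)$. In that case $\|f(T)\|\leqslant M(T)\|f\|_\infty$, and $f_k(T)\to f(T)$ in the weak operator topology whenever $f_k\to f$ boundedly and pointwise on $\D$. We rely on two published results.
\begin{enumerate}
\item[(A)] (Mlak \cite{M}; see also \cite{Ke}.) Every polynomially bounded $T\in\cB(\cH)$ has closed invariant subspaces $\cH_a$ and $\cH_s$, whose direct (not necessarily orthogonal) sum is $\cH$, such that $T|_{\cH_a}$ is absolutely continuous and $T|_{\cH_s}$ is similar to a unitary operator.
\item[(B)] (Bourgain \cite{B}, combined with the Pietsch domination theorem.) There is an absolute constant $\beta$ such that, for every bounded linear map $u$ from the disc algebra $A(\D)$ into a Hilbert space, some probability measure $\mu$ on $\T$ satisfies
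\[
\|u(f)\|^2\leqslant\beta^2\|u\|^2\int|f|^2\,d\mu,\quad f\in A(\D).
\]
\end{enumerate}
The use of (B) in this context goes back to \cite{BP}. The following consequence of it is essentially known.

\begin{lemma}\label{weights}
Let $T\in\cB(\cH)$ be an absolutely continuous polynomially bounded operator, and put $c:=\beta M(T)$. For every $h\in\cH$, there are non-negative functions $\omega_h,\omega_h'\in L^1(m)$, each with integral at most $c^2\|h\|^2$, such that
\[
\|f(T)h\|^2\leqslant\int|f|^2\omega_h\,dm,\qquad\|f(T)^*h\|^2\leqslant\int|f|^2\omega_h'\,dm,\qquad f\in H^\infty.
\]
\end{lemma}

\begin{proof}
By (B), there is a positive measure $\nu$ of mass at most $c^2\|h\|^2$ such that $\|f(T)h\|^2\leqslant\int|f|^2d\nu$ for $f\in A(\D)$. Let $\nu=\omega_h\,m+\nu_s$ be its Lebesgue decomposition. Given a compact set $E\subseteq\T$ with $m(E)=0$, Fatou's peak function theorem provides $g\in A(\D)$ with $g=1$ on $E$ and $|g|<1$ on $\overline\D\setminus E$. For $f\in A(\D)$, the vectors $(f(1-g^k))(T)h$ converge weakly to $f(T)h$. Hence
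\[
\|f(T)h\|^2\leqslant\liminf_{k\to\infty}\int|f|^2|1-g^k|^2\,d\nu=\int_{\T\setminus E}|f|^2\,d\nu.
\]
By regularity, $\nu_s(\T\setminus E)$ can be made arbitrarily small. This proves the first inequality for $f\in A(\D)$. For $f\in H^\infty$, apply it to $f(rz)$ and let $r\uparrow1$. The second inequality is proved in the same way, by regarding $f\mapsto f(T)^*h$ as a linear map into the conjugate Hilbert space of $\cH$.
\end{proof}

The next lemma shows that one outer function can handle a whole square summable family of vectors.

\begin{lemma}\label{smooth}
Let $T$ and $c$ be as in Lemma \ref{weights}, and let $y_1,y_2,\ldots\in\cH$ satisfy $\sum_j\|y_j\|^2<\infty$. Then there is $\varphi\in H^\infty$ such that $\varphi(T)$ is a quasiaffinity and
\begin{equation}\label{kato}
\sum_{j\geqslant1}\sum_{n\geqslant0}|\inp{T^n\varphi(T)h}{y_j}|^2\leqslant c^2\|h\|^2,\quad h\in\cH.
\end{equation}
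\end{lemma}

\begin{proof}
The function $\omega:=\sum_j\omega'_{y_j}$ is integrable. For $k\geqslant1$, let $\varphi_k$ be the outer function with $\varphi_k(0)>0$ and
\[
|\varphi_k|^2=\min\{1,k/(1+\omega)\}\quad\text{a.e. on }\T,
\]
and put $\varphi:=\varphi_1$. Each $\varphi_k/\varphi$ is outer with bounded boundary modulus, and so belongs to $H^\infty$. Also, $\|\varphi_k\|_\infty\leqslant1$ and $\log|\varphi_k|\to0$ in $L^1(m)$, so $\varphi_k\to1$ pointwise on $\D$. Hence
\[
\varphi(T)\,(\varphi_k/\varphi)(T)=(\varphi_k/\varphi)(T)\,\varphi(T)=\varphi_k(T)\to I
\]
in the weak operator topology. It follows that $\varphi(T)$ is injective and has dense range.

Let $p_1,\ldots,p_N$ be polynomials and let $\delta>0$. Let $g$ be an outer function with $|g|^2=\delta+\sum_j|p_j|^2$ on $\T$. Then $g$ is invertible in $H^\infty$. By the Cauchy--Schwarz inequality and Lemma \ref{weights},
\begin{align*}
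\Big|\sum_{j=1}^N\inp{p_j(T)\varphi(T)h}{y_j}\Big|^2
&=\Big|\sum_{j=1}^N\inp{(p_j/g)(T)h}{(g\varphi)(T)^*y_j}\Big|^2\\
&\leqslant\Big(\int\sum_{j=1}^N\frac{|p_j|^2}{|g|^2}\,\omega_h\,dm\Big)\Big(\int|g|^2|\varphi|^2\omega\,dm\Big)\\
&\leqslant c^2\|h\|^2\Big(\delta+\sum_{j=1}^N\|p_j\|_{H^2}^2\Big).
\end{align*}
Let $\delta\to0$. The coefficients of the $p_j$ form an arbitrary finitely supported array, so \eqref{kato} follows by duality in $\ell^2$.
\end{proof}

\begin{theorem}\label{trace}
Let $T\in\cB(\cH)$ be polynomially bounded. If $T$ is the sum of a contraction and a trace class operator, then $T$ is quasisimilar to a contraction.
\end{theorem}

\begin{proof}
Let $T_0$ be a contraction such that $T-T_0$ is of trace class. Then $\Delta:=T^*T-T_0^*T_0$ is self-adjoint and of trace class, and $T^*T\leqslant I+|\Delta|$. Diagonalizing $|\Delta|$, we obtain vectors $y_j$ with $\sum_j\|y_j\|^2<\infty$ and
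\begin{equation}\label{defect}
\|Th\|^2\leqslant\|h\|^2+\sum_{j\geqslant1}|\inp h{y_j}|^2,\quad h\in\cH.
\end{equation}
This inequality also holds for the restriction $T|_{\cH_a}$ in (A), once the $y_j$ are replaced by their orthogonal projections onto $\cH_a$. Moreover, $T$ is similar to the orthogonal sum of $T|_{\cH_a}$ and a unitary operator. It therefore suffices to treat an absolutely continuous $T$ satisfying \eqref{defect}.

Let $\cK$ be the set of those $h\in\cH$ for which
\[
\|h\|_\cK^2:=\|h\|^2+\sum_{j\geqslant1}\sum_{n\geqslant0}|\inp{T^nh}{y_j}|^2<\infty.
\]
This is the graph norm of a closed operator, so $\cK$ is a Hilbert space. For $h\in\cK$, \eqref{defect} gives
\[
\|Th\|_\cK^2=\|Th\|^2+\sum_{j\geqslant1}\sum_{n\geqslant1}|\inp{T^nh}{y_j}|^2\leqslant\|h\|_\cK^2.
\]
Let $\varphi$ be given by Lemma \ref{smooth}. By \eqref{kato}, $\varphi(T)$ maps $\cH$ boundedly into $\cK$. The closure $\cK_0$ of $\varphi(T)\cH$ in $\cK$ is invariant under $T$, and $C:=T|_{\cK_0}$ is a contraction for the norm of $\cK$.

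Define $Y:\cH\to\cK_0$ by $Yh:=\varphi(T)h$, and let $X:\cK_0\to\cH$ be the inclusion map. Both operators are bounded and injective, and they satisfy $YT=CY$ and $TX=XC$. The range of $Y$ is dense by the definition of $\cK_0$. The range of $X$ is dense because it contains $\varphi(T)\cH$. Hence $T$ and $C$ are quasisimilar.
\end{proof}

\begin{remark}
The conclusion of Theorem \ref{trace} cannot be improved to similarity (cf.\ \cite{G}). With $A_k$ and $d_k$ as in Example \ref{construction}, put $r_k:=1-2^{-k}d_k^{-2}$ and $B:=\bigoplus_kb_{r_k}(A_k)$. As in \eqref{near}, we have $\|b_{r_k}(A_k)-I\|\leqslant4d_k(1-r_k)$, so $B-I$ is of trace class. On the other hand, $M(B)\leqslant2$ and $\Mcb(B)=\infty$.
\end{remark}

Theorem \ref{trace} and Example \ref{construction} together locate the exact threshold.

\begin{corollary}\label{dichotomy}
For a non-increasing sequence $(t_i)_{i\geqslant1}$ of positive numbers, the following are equivalent:
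\begin{enumerate}
\item[(i)] $\sum_it_i<\infty$.
\item[(ii)] Every polynomially bounded operator $C+K$, where $C$ is a contraction and $s_i(K)\leqslant t_i$ for all $i$, is quasisimilar to a contraction.
\item[(iii)] Every polynomially bounded operator $S+K$ on $H^2$, where $s_i(K)\leqslant t_i$ for all $i$, is quasisimilar to a contraction.
\end{enumerate}
\end{corollary}

In particular, the choice $t_i=\epsilon/i$ gives a counterexample to Question \ref{Q} that differs from the unilateral shift by an operator of norm at most $\epsilon$ belonging to every Schatten class of exponent $p>1$.

The spectrum of each of our counterexamples is the closed unit disc, and the proof of Theorem \ref{commutant} depends on an open set of eigenvalues of the adjoint. We do not know whether there is a counterexample whose spectrum lies in the unit circle. Such an example would need a different way of controlling the commutant.

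\end{document}
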